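\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wt}{\widetilde}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spec}{\operatorname{Spec}}
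\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hotimes}{\hat{\otimes}}

\begin{document}
\title[A $t$-adic Simpson correspondence]{Vector bundles on perfections:\\ a $t$-adic Simpson correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over the completed algebraic closure $K$ of $\F_p(\!(t)\!)$. We prove that continuous $K$-linear representations of the \'etale fundamental group are equivalent to those vector bundles on the perfection of $X$ that descend to a ``uniformly semistable'' algebraic bundle. There is no condition on the rank, dimension or reduction. We deduce a Narasimhan--Seshadri theorem: for odd $p$, on a general curve over $\F_q(\!(t)\!)$, every semistable bundle of rank $2$ and degree $0$ over the separable closure comes from a representation. The same holds in any given rank once $p$ and the genus are large.
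\end{abstract}
\maketitle

\section{Introduction}
This article identifies the vector bundles in characteristic $p$ that correspond to representations of the fundamental group over a non-archimedean field. As in the theorems of Narasimhan--Seshadri and Simpson, the answer is a semistability condition.

Let $K$ be the completion of an algebraic closure of $\F_p(\!(t)\!)$. Let $X$ be a connected smooth projective variety over $K$, with absolute Frobenius $F$ and \'etale fundamental group $\pi$. The perfection $X^\perf\sim\varprojlim_FX^\an$ is a perfectoid space. There is a fully faithful functor
\[ \Rep_K(\pi)\to\{\text{vector bundles on }X^\perf\},\qquad \rho\mapsto V_\rho,\]
defined on continuous representations on finite dimensional $K$-vector spaces. We say that a vector bundle $E$ on $X$ \emph{comes from} $\rho$ if its pullback $E^\perf$ is isomorphic to $V_\rho$.

In his study of line bundles on perfectoid covers, Heuer \cite[\S1]{He1} suggests that comparing vector bundles on $X$ and $X^\perf$ might lead to a ``$t$-adic Simpson correspondence''. Such a correspondence has to settle the following.

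\begin{Question}\label{q}
Which vector bundles on $X$ come from representations? Does every $V_\rho$ descend to an algebraic bundle at a finite level of the tower $\varprojlim_FX$?
\end{Question}

\begin{Remark}
The closest earlier results are these.
\begin{enumerate}
\item Representations into $\GL_r(\F_{p^m})$ correspond to bundles with an isomorphism $F^{m*}E\cong E$, by Katz \cite[Proposition~4.1.1]{Ka2} and Lange--Stuhler \cite{LS}.
\item Over $\mathbb C_p$, the first part of Question~\ref{q} goes back to Faltings \cite{Fa} and Deninger--Werner \cite{DW}. The latter attach representations to degree $0$ bundles on curves with potentially strongly semistable \emph{reduction}, and ask whether semistability implies this condition. See \cite{Wu,HX} for perfectoid approaches and \cite{XZ} for recent results in rank $2$. We make no claims about mixed characteristic.
\item The passage from $X$ to $X^\perf$ is far from an equivalence. It can trivialise non-torsion line bundles \cite[\S6.1]{He1}, and Kedlaya has found a bundle on $\P^{1,\perf}$ that does not split, hence does not descend \cite[Lecture~3]{Ke}.
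\end{enumerate}
\end{Remark}

\subsection{The correspondence}
Fix a very ample $\O_X(1)$ and a rank $r$. We call a sheaf \emph{$P$-semistable} if it is Gieseker semistable with Hilbert polynomial $P(m):=r\chi(\O_X(m))$. Let $M\subseteq\P^\nu$ be the projective moduli space of such sheaves. Let $Z\subseteq M$ be the closed set of classes containing a sheaf that is not locally free, or whose Frobenius pullback is not $P$-semistable. Choose homogeneous equations $z_i$ for $Z$ with coefficients in $\O_K$, and put
\[ d_Z(x):=\max_i|z_i(x)|,\]
where $x\in M(K)$ is represented by a vector of norm $1$.

\begin{Definition}
A vector bundle $E$ of rank $r$ on $X$ is \emph{uniformly semistable} if $F^{n*}E$ is $P$-semistable for all $n\gg0$ and $\liminf_n d_Z([F^{n*}E])>0$.
\end{Definition}

On a curve, $M$ is the moduli space of semistable bundles of rank $r$ and degree $0$, and $Z$ is the locus destabilised by Frobenius. A strongly semistable bundle is one whose Frobenius orbit avoids $Z$. We require in addition that the orbit does not approach $Z$. The two conditions differ, see \S\ref{s:laszlo}.

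Our first main result answers Question~\ref{q} completely.

\begin{Theorem}\label{t:A}
Let $X$ be any connected smooth projective variety over $K$.
\begin{enumerate}
\item A vector bundle on $X$ comes from a continuous representation of $\pi$ if and only if it is uniformly semistable.
\item Every $V_\rho$ is the pullback of a uniformly semistable bundle along one of the projections $X^\perf\to X$.
\end{enumerate}
Hence $\rho\mapsto V_\rho$ is an equivalence of tensor categories
\[\Rep_K(\pi)\xrightarrow{\sim}\left\{\begin{array}{c}\text{vector bundles on $X^\perf$ that descend to a}\\ \text{uniformly semistable bundle at some finite level}\end{array}\right\}.\]
\end{Theorem}

In particular, uniform semistability is independent of all choices. It is preserved by tensor products, duals and pullbacks.

\subsection{The case of general curves}
On every curve of genus $g\geq 2$ there are semistable bundles that Frobenius destabilises, so semistability alone cannot suffice over $K$. Our second main result is that it does suffice over a dense subfield, for general curves and bounded rank.

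By a \emph{local field} we mean a subfield $L=\F_q(\!(u)\!)$ of $K$, where $0<|u|<1$ and $u$ is algebraic over $\F_p(\!(t)\!)$. Its separable closure $L^\sep$ is dense in $K$. Let $\mathcal C\to S$ be a family of smooth projective curves of genus $g\geq2$ over a smooth $\F_p$-variety, with surjective Kodaira--Spencer map. For example, $S$ can be an \'etale chart of the moduli stack of curves.

\begin{Theorem}\label{t:B}
Let $L$ be a local field, and let $r\geq 2$ satisfy
\begin{equation}\label{eq:bound}
p\,\bigl(g+1-\lfloor r^2/4\rfloor\bigr)>(r^2-1)(g-1).
\end{equation}
For all $s\in S(L)$ outside a closed set of measure zero, every semistable bundle of degree $0$ and rank at most $r$ on $\mathcal C_s\otimes_LL^\sep$ comes from a continuous representation of $\pi_1(\mathcal C_{s,K})$. For these curves, the bundles coming from representations form a dense open subset of $M(K)$ in the $t$-adic topology.
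\end{Theorem}

Condition \eqref{eq:bound} holds for $r=2$, all odd $p$ and all $g$. It holds for arbitrary $r$ if $p>2r^2$ and $g\geq r^2/2$. Some bound on the rank is necessary, see \S\ref{s:rank}. In genus $2$ the genericity condition becomes explicit.

\begin{Theorem}\label{t:C}
Let $p$ be any prime, and let $C$ be a curve of genus $2$ over a local field $L$ with non-zero Kodaira--Spencer class. Then every semistable bundle of rank $2$ and degree $0$ on $C_{L^\sep}$ comes from a representation. Consequently, for every curve of genus $2$ over $\overline{\F_p(\!(t)\!)}$ that is not defined over $\overline\F_p$, representations form a dense open subset of $M(K)$ in rank $2$.
\end{Theorem}

By Theorem~\ref{t:main} below, the bundles in these theorems acquire transition matrices congruent to $1$ on a finite cover. So in these cases the equal characteristic form of the question of Deninger--Werner has a positive answer.

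\subsection{Method}
Away from $Z$, Frobenius pullback is a $t$-adic contraction on small balls of $M(K)$. Approximation over a local field makes its orbits recurrent, so they converge to periodic points, to which Lange--Stuhler applies. Periodic points of such maps are also central in \cite{EM,LSZ}, and the contraction is familiar from lifts of Frobenius \cite{Xie}.

For part (2) of Theorem~\ref{t:A}, we apply Artin approximation to the formal family of bundles attached to a universal deformation. For Theorem~\ref{t:B}, we show that a Frobenius-destabilised bundle over $L^\sep$ imposes a differential equation on the moduli point of the curve. This combines jets in characteristic $p$, as in Buium--Voloch \cite{BV}, with a version of the estimates for isomonodromic deformations of Biswas--Heu--Hurtubise \cite{BHH} and Landesman--Litt \cite{LL}.

\section{Small bundles}
Vectors, matrices and cochains carry the maximum norm. We write $a^{(p)}$ for the result of raising all entries of $a$ to the $p$-th power. We regard the residue field $\overline\F_p$ as a subfield of $K$, and we use rigid GAGA freely. On projective space we use the metric $d(x,y)=\max|x_iy_j-x_jy_i|$, computed with representatives of norm $1$.

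\subsection{Recollections on the universal cover}
Let $Y$ range over the pointed connected finite \'etale Galois covers of $X$, and put $\wt X=\varprojlim_Y Y^\perf$. This is a $\pi$-torsor over $X^\perf$. Its ring of functions $\wt\O(U)$ over an affinoid $U\subseteq X^\an$ is the completion of $\bigcup_{Y,n}\O(U\times_XY)^{1/p^n}$ for the supremum norm.

Let $\mathfrak U=(U_i)$ be a finite affinoid cover of $X^\an$, and let $\wt C^\bullet$ be the \v Cech complex of $\wt\O$. The next lemma is a quantitative form of the Primitive Comparison Theorem \cite{He2} in low degree. It has a short direct proof.

\begin{Lemma}\label{l:acyclic}
The kernel of $d:\wt C^0\to\wt C^1$ is $K$. For all $a\in\wt C^1$ and $\delta>0$, there is $b\in\wt C^0$ with $\|b\|\leq2\|a\|$ and $\|a-db\|\leq\max(2\|da\|,\delta)$.
\end{Lemma}
\begin{proof}
Fix $Y$. The \v Cech complex $C^\bullet(Y)$ of the pullback of $\mathfrak U$ is a complex of Banach spaces with finite dimensional cohomology $H^\bullet(Y,\O)$. So its differentials have closed image.

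The space $H^1(Y,\O)$ has a basis of classes that are either fixed by $F$ or killed by a power of $F$. Let $\alpha_k$ be cocycles representing this basis. A class of the first kind dies on an Artin--Schreier cover. For the second kind, $\alpha_k^{p^n}=d\beta$ gives $\alpha_k=d(\beta^{1/p^n})$. Thus every $\alpha_k$ lies in $d\wt C^0$.

By the open mapping theorem, every $a\in C^1(Y)$ can be written as $a=\sum\lambda_k\alpha_k+db_0+e$, where $|\lambda_k|$ and $\|b_0\|$ are $O(\|a\|)$ and $\|e\|=O(\|da\|)$. Hence there is a constant $\kappa$, depending only on $Y$, and $b\in\wt C^0$ such that
\[\|b\|\leq\kappa\|a\|,\qquad\|a-db\|\leq\kappa\|da\|.\]
Given $a\in C^1(Y)^{1/p^n}$, apply this to $a^{p^m}$ for $m\gg n$ and take $p^m$-th roots. This replaces $\kappa$ by $\kappa^{1/p^m}\leq2$. Such cochains are dense in $\wt C^1$, so the second claim follows.

Similarly, the distance from $b\in C^0(Y)$ to $K$ is $O(\|db\|)$. Taking roots and passing to the completion bounds this distance by $2\|db\|$ on all of $\wt C^0$. This gives the first claim.
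\end{proof}

For a continuous $\rho:\pi\to\GL_r(K)$, the bundle $V_\rho$ is given by
\[V_\rho(U^\perf)=\{v\in\wt\O(U)^r\mid\rho(\gamma)\gamma(v)=v\text{ for all }\gamma\in\pi\}.\]
Vector bundles on perfectoid spaces satisfy $v$-descent \cite[Theorem~3.5.8]{KL}, and $\O(\wt X)=K$. Hence $\rho\mapsto V_\rho$ is a tensor equivalence onto the bundles on $X^\perf$ that are trivial on $\wt X$, with inverse $H^0(\wt X,-)$. Frobenius is an automorphism of $X^\perf$ and $F^*V_\rho=V_{\rho^{(p)}}$. So $E$ comes from a representation if and only if $F^*E$ does.

\subsection{Recollections on moduli of sheaves}\label{s:moduli}
We use the construction of $M$ in \cite[\S\S4.3--4.4]{HL}, which is valid in characteristic $p$ by \cite{La}. Take $m\gg0$, so that all $P$-semistable sheaves are $m$-regular, and then $l\gg m$. Put $N=P(m)$ and $H=H^0(X,\O(l-m))$. The Quot scheme of quotients $\O(-m)^N\to E$ with Hilbert polynomial $P$ is embedded in a projective space by the Pl\"ucker vector $w$ of the surjection
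\[f:K^N\otimes H\to H^0(X,E(l)).\]
Let $R$ be the open subscheme where $E$ is $P$-semistable and $K^N\to H^0(X,E(m))$ is bijective. It is defined over any field of definition of $(X,\O_X(1))$. The following hold over every algebraically closed extension.
\begin{enumerate}
\item[(M1)] $R$ is the locus of $\SL_N$-semistable points in its closure, and $M=R/\!/\SL_N$ is a good quotient. The points of $M$ are the $S$-equivalence classes.
\item[(M2)] Points of $R$ with isomorphic sheaves lie in the same orbit. For each $y\in R$ there is a one-parameter subgroup $\lambda$ such that $\lim_{s\to0}\lambda(s)y$ lies in $R$ and has the polystable sheaf $\operatorname{gr}E_y$.
\item[(M3)] A point of the Quot scheme is unstable if and only if there is a subspace $V'$ with $N\dim f(V'\otimes H)<P(l)\dim V'$. In that case $\lambda(s)w\to0$ for a one-parameter subgroup $\lambda$ acting by scalars on $V'$ and on a chosen complement.
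\end{enumerate}

Let $R^\circ\subseteq R$ be the invariant open set where $E$ is locally free and $F^*E$ is $P$-semistable. Then $Z$ is the image of $R\setminus R^\circ$, which is closed by (M1).

Write $(-)^{(p)}$ for base change along the Frobenius of $K$. Pulling back the universal family on $X^{(p)}\times R^{\circ(p)}$ along the relative Frobenius of $X$ gives an invariant morphism $R^{\circ(p)}\to M$. Over $M\setminus Z$ it descends to a $K$-morphism $V:(M\setminus Z)^{(p)}\to M$. Thus $[E]\mapsto[F^*E]$ is a well-defined map
\[\psi:(M\setminus Z)(K)\to M(K),\qquad\psi(x)=V(x^{(p)}).\]

\subsection{Definition of small bundles and basic properties}
Let $\sigma:\pi\to\GL_r(\F_q)$ be a representation factoring through $\operatorname{Gal}(Y/X)$. By \'etale descent it defines a bundle $W=W_\sigma$ on $X$ whose pullback to $Y$ is $\O_Y^r$. Endomorphisms of $W$ over an affinoid $U$ are the matrices $a$ over $\O(U\times_XY)$ that satisfy $\sigma(\gamma)\gamma(a)=a\sigma(\gamma)$. This gives them a norm. For a $1$-cocycle $c=(c_{ij})$ of automorphisms of $W$ on a finite affinoid cover, let $W^c$ be the bundle obtained by regluing.

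\begin{Definition}
A vector bundle on $X$ is \emph{small} if it is isomorphic to $W_\sigma^c$ for some $\sigma$ and some cocycle $c$ with $\|c-1\|<1$.
\end{Definition}

Frobenius improves smallness, because
\begin{equation}\label{eq:frob}
F^*W_\sigma^c=W_{\sigma^{(p)}}^{c^{(p)}},\qquad\|c^{(p)}-1\|=\|c-1\|^p.
\end{equation}
We also allow cocycles with coefficients in an affinoid $K$-algebra $A$, using a residue norm on $A$ and the tensor product norm. Then $W^c$ is a bundle on $X^\an\times\Sp A$.

\begin{Proposition}\label{p:small}
If $\|c-1\|\leq1/32$, then the pullback of $W^c$ to $\wt X\times\Sp A$ is trivial. In a suitable global basis, $\pi$ acts through a continuous representation $\rho_A:\pi\to\GL_r(A)$. In particular, every small bundle comes from a representation.
\end{Proposition}
\begin{proof}
The Banach space $A$ is of countable type, so it has a $\frac12$-orthogonal Schauder basis \cite[\S2.7.2]{BGR}. Expanding in this basis shows that Lemma~\ref{l:acyclic} holds for $\wt C^\bullet\hotimes A$, with $A$ in place of $K$ and $4$ in place of $2$.

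Write $c=1+a$ and $\epsilon=\|a\|$. The cocycle relation gives $\|da\|\leq\epsilon^2$. Choose a matrix cochain $b$ with $\|b\|\leq4\epsilon$ and $\|a-db\|\leq4\epsilon^2$. Then
\[\|(1+b_i)c_{ij}(1+b_j)^{-1}-1\|\leq16\epsilon^2\leq\epsilon/2.\]
Iterating, we obtain $h_i\in\GL_r(\wt\O(U_i)\hotimes A)$ with $c_{ij}=h_i^{-1}h_j$. This is the trivialisation.

In the resulting basis, $\gamma$ acts by $\rho_A(\gamma)=h_i\sigma(\gamma)\gamma(h_i)^{-1}$. This matrix is independent of $i$, as $\sigma(\gamma)\gamma(c_{ij})=c_{ij}\sigma(\gamma)$. So it has entries in $A$, and $\rho_A$ is a continuous homomorphism. For the last sentence, take $A=K$ and first apply \eqref{eq:frob} repeatedly.
\end{proof}

The next two lemmas compare smallness with the topology of the moduli space.

\begin{Lemma}\label{l:family}
Let $0\in\Sp A$ be a point with ideal $(x_1,\dots,x_s)$. Let $\cE$ be a bundle on $X^\an\times\Sp A$ with fibre $W$ at $0$, and let $\epsilon>0$. For all sufficiently small $\delta\in K^\times$, the restriction of $\cE$ to $A\langle x/\delta\rangle$ is of the form $W^c$ with $\|c-1\|\leq\epsilon$.
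\end{Lemma}
\begin{proof}
By projectivity, the isomorphism at $0$ lifts to maps $\phi_i:W\hotimes A\to\cE$ over $U_i\times\Sp A$. The cokernel of $\phi_i$ is killed by an element $1-\sum x_ka_k$. We give $A\langle x/\delta\rangle=A\langle T\rangle/(x-\delta T)$ its residue norm, so that $\|x_k\|\leq|\delta|$. For small $\delta$ the above element becomes a unit, so $\phi_i$ becomes an isomorphism.

After this first restriction, $c_{ij}:=\phi_i^{-1}\phi_j$ is defined and $c-1=\sum x_kb_k$ for some cochains $b_k$. On shrinking further, its norm is $O(|\delta|)$.
\end{proof}

\begin{Lemma}\label{l:converge}
The bundle $W=W_\sigma$ is $P$-semistable and $[W]\notin Z$. If $c$ is a cocycle on a fixed cover and $\|c-1\|$ is sufficiently small, then $W^c$ is $P$-semistable. Moreover, $[W^c]\to[W]$ as $c\to1$.
\end{Lemma}
\begin{proof}
Any $K$-linear representation $\tau$ of $\operatorname{Gal}(Y/X)$ defines a bundle $W_\tau$. Its Hilbert polynomial is $\dim\tau\cdot\chi(\O_X(m))$, by Riemann--Roch on $Y$. A saturated subsheaf of degree $\geq0$ in a trivial bundle on $Y$ is constant, so $W_\tau$ is slope stable if $\tau$ is irreducible.

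Hence $W$ is $P$-semistable, and any sheaf $S$-equivalent to it is an iterated extension of such $W_\tau$. This sheaf is locally free, and its Frobenius pullback is an iterated extension of the $W_{\tau^{(p)}}$. Therefore $[W]\notin Z$.

Now fix $k\geq m$. The alternating \v Cech complexes of $W(k)$ and $W^c(k)$ have the same terms $C^\bullet$, and their differentials satisfy $d_c\to d$ in operator norm. Choose a continuous projection $e:C^0\to H^0(W(k))$. The bounded complex of Banach spaces
\[0\to C^0\xrightarrow{(d_c,e)}C^1\oplus H^0(W(k))\xrightarrow{(d_c,0)}C^2\to\cdots\]
is exact for $c=1$. By the open mapping theorem and successive approximation, it is exact for $c$ near $1$, with uniform bounds on preimages. So $W^c(k)$ has no higher cohomology and $e:H^0(W^c(k))\to H^0(W(k))$ is bijective. The section $s^c$ corresponding to $s\in H^0(W(k))$ tends to $s$ in $C^0$.

Taking $k=m,\dots,m+\dim X$ shows that $W^c$ has Hilbert polynomial $P$. A basis $(s_j)$ of $H^0(W(m))$ defines a point $y\in R(K)$. For $c$ near $1$, the $s_j^c$ generate $W^c(m)$ and define a point $y^c$ of the Quot scheme. Taking $k=l$ and composing with $e$, we see that the surjections $f$ of \S\ref{s:moduli} converge. Thus $y^c\to y$, and we conclude because $R$ is open.
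\end{proof}

\section{The $t$-adic Simpson correspondence}
We prove the following more precise form of Theorem~\ref{t:A}(1).

\begin{Theorem}\label{t:main}
For a vector bundle $E$ on $X$, the following are equivalent.
\begin{enumerate}
\item $E$ comes from a continuous representation of $\pi$.
\item $F^{n*}E$ is small for some $n$.
\item $F^{n*}E$ is $P$-semistable for $n\gg0$, and the points $[F^{n*}E]$ converge to a periodic cycle of $\psi$ in $M\setminus Z$.
\item $E$ is uniformly semistable.
\end{enumerate}
\end{Theorem}

\subsection{Representations are algebraic}

\begin{Proposition}\label{p:algebraic}
For every continuous $\rho:\pi\to\GL_r(K)$, there are $n\geq0$ and a small bundle that comes from $\rho^{(p^n)}$.
\end{Proposition}
\begin{proof}
By compactness $\rho$ preserves a lattice, so we may assume that it takes values in $\GL_r(\O_K)$. Its reduction has open kernel, hence is a representation $\sigma:\pi\to\GL_r(\F_q)$.

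\emph{Step 1: the deformation space.} The group $\pi$ has finitely many topological generators $\gamma_i$ \cite[X, 2.9]{SGA1}. Let $\Gamma\to\pi$ be the corresponding surjection from a free profinite group. Let $x$ be a tuple of variables consisting of one $r\times r$ matrix $x_i$ for each $i$. Define $\Gamma\to\GL_r(\F_q[[x]])$ by $\gamma_i\mapsto\sigma(\gamma_i)+x_i$, and let $I$ be the smallest ideal modulo which it factors through $\pi$. The following is immediate.
\begin{enumerate}
\item[($*$)] Let $a$ be a tuple in a Banach $K$-algebra with $\|a\|<1$. Then $\gamma_i\mapsto\sigma(\gamma_i)+a_i$ extends to a continuous representation of $\pi$ if and only if $I$ vanishes at $a$.
\end{enumerate}
Let $K\{x\}$ be the local ring of convergent power series, and put $B=K\{x\}/IK\{x\}$, with maximal ideal $\m$. It is the colimit of the affinoid algebras $A_\delta=K\langle x/\delta\rangle/(I)$ for $0<|\delta|<1$. By construction we have compatible representations $\rho_k:\pi\to\GL_r(B/\m^k)$, and these have \emph{finite} image.

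\emph{Step 2: a convergent family of bundles.} By \'etale descent, the $\rho_k$ define compatible bundles $\cE_k$ on $X\times\Spec B/\m^k$, with $\cE_1=W_\sigma$ and $H^0(\wt X,\cE_k)=\rho_k$. As $W_\sigma(m)$ has no higher cohomology, the modules $H^0(\cE_k(m))$ have compatible bases. We obtain a point of $R(\widehat B)$.

The ring $B$ is noetherian and henselian. It is $F$-finite because $K$ is perfect, and hence excellent \cite[Theorem~2.5]{Ku}. By Artin--Popescu approximation \cite[Tag~07QY]{St}, there is a point of $R(B)$ that agrees with the formal one modulo $\m^2$. For small $\delta$, this gives a vector bundle $\cE$ on $X\times\Spec A_\delta$ with $\cE/\m^2\cE\cong\cE_2$.

\emph{Step 3: the family is complete.} Shrink $\delta$ so that Lemma~\ref{l:family} applies with $\epsilon=1/32$. Then all fibres of $\cE$ are small, and Proposition~\ref{p:small} gives $\rho':\pi\to\GL_r(A_\delta)$ such that $\cE_y$ comes from $\rho'_y$ for every point $y$.

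Modulo $\m^2$, the representation $\rho'$ is isomorphic to $H^0(\wt X,\cE_2)=\rho_2$. After conjugating by an element of $\GL_r(B)$ and shrinking $\delta$, it is equal to $\rho_2$. The tuple $a=(\rho'(\gamma_i)-\sigma(\gamma_i))_i$ then satisfies $a\equiv x$ modulo $\m^2$. Shrinking again gives $\|a\|<1$, so $I$ vanishes at $a$ by ($*$).

Lift $a$ to a tuple $\tilde a\equiv x$ modulo $(x)^2$ in $K\{x\}$. By the inverse function theorem, $x\mapsto\tilde a$ is an automorphism of $K\{x\}$. It maps $IK\{x\}$ into itself, and hence onto itself since the ring is noetherian. So $y\mapsto a(y)$ is an automorphism of the germ of $\Sp A_\delta$ at $0$.

Finally, the tuples $(\rho^{(q^n)}(\gamma_i)-\sigma(\gamma_i))_i=(\rho(\gamma_i)-\sigma(\gamma_i))_i^{(q^n)}$ tend to $0$, and they are zeros of $I$ by ($*$). For large $n$ they are therefore of the form $a(y)$. Then $\rho'_y=\rho^{(q^n)}$, and $\cE_y$ is the required bundle.
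\end{proof}

\subsection{Frobenius orbits}
For $\epsilon>0$, let $M_\epsilon$ be the closed subset of $M(K)$ where $d_Z\geq\epsilon$.

\begin{Proposition}\label{p:orbit}
Suppose that all iterates $x_n=\psi^n(x_0)$ lie in $M_\epsilon$. Then they converge to a periodic cycle of $\psi$ in $M_\epsilon$. Moreover, the orbit of any point sufficiently close to $x_0$ stays in $M_\epsilon$.
\end{Proposition}
\begin{proof}
We can describe $V$ by finitely many tuples $G_j$ of homogeneous polynomials with coefficients in $\O_K$, in the following sense. At each point of $(M\setminus Z)^{(p)}$ some $G_j$ is non-zero, and every $G_j$ that is non-zero there represents $V$. By the Nullstellensatz, a power of each $z_i^{(p)}$ lies in the ideal generated by the entries of the $G_j$ and the equations of $M^{(p)}$. Hence there is $0<\kappa\leq1$ with
\[\max_j\|G_j(x^{(p)})\|\geq\kappa\quad\text{for all }x\in M_\epsilon.\]
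Choose $0<\eta<\epsilon$ with $\eta^{p-1}\leq\kappa/2$.

Let $x\in M_\epsilon$, and choose $j$ with $\|G_j(x^{(p)})\|\geq\kappa$. Let $0<\delta\leq\eta$, let $x'\in\P^\nu(K)$ satisfy $d(x,x')\leq\delta$, and let $G'$ be a tuple of the same degree with $\|G'-G_j\|\leq\delta^p$. For suitable representatives we have $\|x^{(p)}-x'^{(p)}\|\leq\delta^p$. It follows that $G'(x'^{(p)})\neq0$ and
\begin{equation}\label{eq:contract}
d\bigl(\psi(x),[G'(x'^{(p)})]\bigr)\leq\delta^p/\kappa\leq\delta/2.
\end{equation}
If $x'\in M(K)$, then $x'\in M_\epsilon$ because $\eta<\epsilon$. Taking $G'=G_j$, we see that on $M_\epsilon$ the map $\psi$ at least halves all distances $\leq\eta$. This proves the last assertion.

The algebraic closure of $\F_p(\!(t)\!)$ is dense in $K$. So there are a local field $L$, tuples $G_j'$ over $L$ with $\|G_j'-G_j\|\leq\eta^p$, and $x_0'\in\P^\nu(L)$ with $d(x_0,x_0')\leq\eta$. Using \eqref{eq:contract} inductively, we get points $x_n'\in\P^\nu(L)$ with $d(x_n,x_n')\leq\eta$ for all $n$.

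Since $\P^\nu(L)$ is compact, there are $a<b$ with $d(x_a,x_b)\leq\eta$. Then $d(x_{a+k},x_{b+k})\leq2^{-k}\eta$ for all $k$. So $(x_n)$ converges along each residue class modulo $b-a$. By continuity of $\psi$, the limits form a cycle.
\end{proof}

\begin{Lemma}\label{l:periodic}
The polystable representative of a periodic point of $\psi$ is of the form $W_\sigma$.
\end{Lemma}
\begin{proof}
Call it $W$. It is locally free, since the cycle avoids $Z$. If $W=\bigoplus W_i$ with $W_i$ stable, then $F^*W=\bigoplus F^*W_i$ is $P$-semistable. So the number of Jordan--H\"older factors does not decrease under $\psi$, and is therefore constant on the cycle. Thus each $F^*W_i$ is stable and $F^*W$ is again polystable. Going around the cycle gives $F^{k*}W\cong W$ for some $k>0$. The claim now follows from \cite[Proposition~4.1.1]{Ka2} or \cite{LS}.
\end{proof}

\subsection{Lifting limits from the moduli space}
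We need to pass from convergence in $M$ to convergence of bundles. Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. For a valued field $L$, let $L^\omega$ be the valued field of bounded sequences in $L$ modulo those with $\lim_\omega|a_n|=0$. Then $K^\omega$ is algebraically closed, and $L^\omega=L$ if $L$ is a local field. Representatives of norm $1$ assign to every sequence of $L$-points of a projective space a limit over $L^\omega$.

The following variant of Langton's theorem is proved by the method of Kempf--Ness.

\begin{Lemma}\label{l:langton}
Let $L$ be either $K$ or a local field over which $(X,\O_X(1))$ is defined. For every sequence $y_n\in R(L)$ there are $h_n\in\SL_N(L)$ with $\lim_\omega h_ny_n\in R(L^\omega)$.
\end{Lemma}
\begin{proof}
Let $w_n$ be a Pl\"ucker vector of $y_n$. By (M1), some invariant polynomial of positive degree is non-zero at $w_n$, so its orbit is bounded away from $0$. After translating and scaling, we may assume
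\[\|w_n\|=1,\qquad\|hw_n\|\geq\tfrac12\quad\text{for all }h\in\SL_N(L).\]
Every element of $\SL_N(L^\omega)$ lifts to a bounded sequence in $\SL_N(L)$. So $w=\lim_\omega w_n$ satisfies $\|hw\|\geq\frac12$ for all $h\in\SL_N(L^\omega)$. It defines a point in the closure of $R$, and by (M3) no destabilising subspace $V'$ is defined over $L^\omega$. For $L=K$ we conclude by (M1).

For a local field $L$, we must also exclude subspaces over a finite extension $L'$. Regard $w$ as a Kronecker module $f:L^N\otimes H\to Q$. We know that $N\dim Q'\geq P(l)\dim V'$ for every submodule $(V',Q')$. This inequality is additive in short exact sequences, so it also holds for submodules of direct sums of copies of $f$. Viewed over $L$, the module $f\otimes L'$ is such a direct sum. Hence it has no destabilising subspace.
\end{proof}

\begin{Lemma}\label{l:lift}
Let $E_n$ be $P$-semistable sheaves with $[E_n]\to[W_\sigma]$, where $W_\sigma$ is polystable. Then some $E_n$ is a small vector bundle.
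\end{Lemma}
\begin{proof}
Represent $W_\sigma$ by $y_\sigma\in R(K)$. By Lemma~\ref{l:family}, there is $\delta>0$ such that all points of $R(K)$ within distance $\delta$ of $y_\sigma$ give small bundles.

By Lemma~\ref{l:langton}, we can represent $E_n$ by $y_n\in R(K)$ with $y=\lim_\omega y_n\in R(K^\omega)$. The map $R\to M$ is given by polynomials without common zero on $R$, so $y$ maps to $[W_\sigma]$. By (M2), there is $h\in\SL_N(K^\omega)$ with $d(hy,y_\sigma)<\delta$. Lift $h$ to a bounded sequence $h_n\in\SL_N(K)$. Then $d(h_ny_n,y_\sigma)<\delta$ for some $n$.
\end{proof}

\subsection{Proof of the correspondence}
\begin{proof}[Proof of Theorem~\ref{t:main}]
Proposition~\ref{p:small} gives (2)$\Rightarrow$(1). For (2)$\Rightarrow$(3), apply \eqref{eq:frob} and Lemma~\ref{l:converge} to each of the finitely many representations $\sigma^{(p^j)}$. The implication (3)$\Rightarrow$(4) is clear. Proposition~\ref{p:orbit} and Lemmas~\ref{l:periodic} and \ref{l:lift} give (4)$\Rightarrow$(2).

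Assume (1). By Proposition~\ref{p:algebraic}, after replacing $E$ by a Frobenius pullback we have $E^\perf\cong(W^c)^\perf$ with $\|c-1\|<1$. So there are isomorphisms $\phi_i:W^\perf\to E^\perf$ over $U_i^\perf$ with $\phi_i^{-1}\phi_j=c_{ij}$. For $k\gg0$, we can approximate them by maps $\phi_i'$ defined over $\O(U_i)^{1/p^k}$ with $\|\phi_i^{-1}\phi_i'-1\|<1$.

The $\phi_i'$ are invertible at every point, hence are isomorphisms. The cocycle $c_{ij}'=\phi_i'^{-1}\phi_j'$ satisfies $\|c'-1\|<1$. Identifying $\O^{1/p^k}$ with $\O$ by the $p^k$-th power map, we obtain $F^{k*}E\cong(F^{k*}W)^{c'^{(p^k)}}$. This is (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Part (1) is contained in Theorem~\ref{t:main}. For part (2), Proposition~\ref{p:algebraic} gives a small, hence uniformly semistable, bundle $E$ with $E^\perf\cong F^{n*}V_\rho$. This says that $V_\rho$ is the pullback of $E$ along the $n$-th projection.
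\end{proof}

\section{The case of general curves}
On a curve, every semistable sheaf is locally free. In degree $0$, its Frobenius pullback is semistable if and only if the same is true for its Jordan--H\"older factors. So $[E]\in Z$ if and only if $F^*E$ is unstable. This reduces Theorems~\ref{t:B} and \ref{t:C} to a statement about a single Frobenius pullback.

\begin{Proposition}\label{p:compact}
Let $C$ be a smooth projective geometrically connected curve over a local field $L$. Suppose that $F^*E$ is semistable for every semistable bundle $E$ of rank $r$ and degree $0$ on $C_{L^\sep}$. Then all these bundles come from representations, and the bundles coming from representations form a dense open subset of $M(K)$.
\end{Proposition}
\begin{proof}
Let $E$ be defined over a finite separable extension $L'$ of $L$. All $F^{n*}E$ are semistable and defined over $L'$. Suppose that $d_Z([F^{n*}E])\to0$ along a subsequence. Applied to this subsequence, Lemma~\ref{l:langton} gives a point of $R(L')$ lying over $Z$. This contradicts the hypothesis. So $E$ is uniformly semistable, and Theorem~\ref{t:main} applies.

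Openness follows from Proposition~\ref{p:orbit}. For curves $R$ is smooth, so \'etale coordinates show that $R(L^\sep)$ is dense in $R(K)$. This gives density.
\end{proof}

From now on we assume \eqref{eq:bound}, except in the proof of Theorem~\ref{t:C}. We put
\[e:=g+1-\lfloor r^2/4\rfloor,\qquad D:=(r^2-1)(g-1),\]
so that \eqref{eq:bound} reads $pe>D$. It implies $p>r$. If $r\geq4$, it implies $p>r^2-1>2r$.

\subsection{Preparation: deformation lemmas}
Let $C$ be a curve of genus $g$ over an algebraically closed field $k$ of characteristic $p$. Let $E$ be a semistable bundle of degree $0$ and rank at most $r$. Suppose that $F^*E$ is unstable, and let $0\neq A\subsetneq F^*E$ be a step of its Harder--Narasimhan filtration. Put $\cG=\mathcal Hom(A,F^*E/A)$, so that $H^0(C,\cG)=0$.

The canonical connection $\nabla$ on $F^*E$ induces an $\O_C$-linear map
\[\theta:T_C\to\cG.\]
It is non-zero, as otherwise $A$ would descend to a subbundle of $E$ of positive degree by Cartier descent \cite[Theorem~5.1]{Ka1}.

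\begin{Lemma}\label{l:rank}
The map $\theta_*:H^1(C,T_C)\to H^1(C,\cG)$ has rank at least $e$.
\end{Lemma}
\begin{proof}
Every non-zero subsheaf of $\cG$ has negative degree. For $r\leq3$ this is clear, since $A$ or $F^*E/A$ is a line bundle. For $r\geq4$ we apply \cite{IMP} to the Harder--Narasimhan factors: a tensor product of two semistable bundles is semistable if $p$ exceeds twice the sum of their ranks.

Let $T'\subseteq\cG$ be the saturation of $\theta(T_C)$, of degree $-a<0$. Then $H^1(T_C)$ surjects onto $H^1(T')$, which has dimension $a+g-1$. The kernel of $H^1(T')\to H^1(\cG)$ is $H^0(\cG/T')$.

Let $\mathcal B\subseteq\cG/T'$ be the subsheaf generated by the global sections. Its preimage in $\cG$ has negative degree, so $\deg\mathcal B\leq a-1$. It contains a trivial subsheaf of full rank, with quotient of length $\deg\mathcal B$. Hence
\[h^0(\cG/T')=h^0(\mathcal B)\leq\deg\mathcal B+\rk\mathcal B\leq a+\rk\cG-2.\]
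So $\theta_*$ has rank at least $g+1-\rk\cG\geq e$.
\end{proof}

Let $C_n$ be a flat deformation of $C$ over $k[\varepsilon]/\varepsilon^{n+1}$, where $n<p$. Since $\varepsilon^p=0$, the absolute Frobenius of $C_n$ factors through a map $f_n:C_n\to C$. Thus $f_n^*E$ is a canonical deformation of $F^*E$.

\begin{Lemma}\label{l:obstruction}
There is at most one extension of $A$ to a subbundle of $f_n^*E$. Suppose that $A$ extends over $C_{n-1}$, where $1\leq n<p$. If two lifts $C_n,C_n'$ of $C_{n-1}$ differ by $\xi\in H^1(C,T_C)$, then the obstructions in $H^1(C,\cG)$ to extending further differ by $\pm\theta_*(\xi)$.
\end{Lemma}
\begin{proof}
The local extensions from order $n-1$ to order $n$ form a $\cG$-torsor, whose class is the obstruction. Uniqueness follows from $H^0(C,\cG)=0$.

The curve $C_n'$ is obtained from $C_n$ by regluing with automorphisms $1+\varepsilon^n\xi_{ij}$. These fix $p$-th powers. So they act on $f_n^*E=\O_{C_n}\otimes_{\O_C}E$ through the first factor, that is, by $1+\varepsilon^n\nabla_{\xi_{ij}}$. This changes the obstruction cocycle by $\pm\theta(\xi_{ij})$.
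\end{proof}

\subsection{Counting jets}
Let $d=\dim S$. Let $J_n(S)$ be the scheme of $n$-jets, whose $k$-points are $S(k[\varepsilon]/\varepsilon^{n+1})$. It is smooth of dimension $(n+1)d$. A geometric point of $J_{p-1}(S)$ defines a deformation $C_{p-1}$ of a curve $C$. We call the jet \emph{bad} if there are $E$ and $A$ as above, with $E$ stable, such that $A$ extends to a subbundle of $f_{p-1}^*E$.

\begin{Proposition}\label{p:jets}
The bad jets lie in a closed subscheme $\Sigma\subseteq J_{p-1}(S)$ of dimension less than $pd$.
\end{Proposition}
\begin{proof}
Twisting by a line bundle does not affect the condition, so we may assume that $\det E$ is trivial. Take a finite type \'etale cover $T$ of the relative moduli spaces of stable bundles with trivial determinant and ranks $2,\dots,r$, such that $T$ carries a universal bundle. Then $T\to S$ is smooth of relative dimension at most $D$.

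Let $T^{(p)}=T\times_{S,F}S$. It parametrises bundles on the Frobenius twists of the fibres of $\mathcal C$. Pulling back by relative Frobenius, we get a bundle on $\mathcal C\times_ST^{(p)}$ whose geometric fibres are the $F^*E$. Let $Q\to T^{(p)}$ be the open subscheme of its relative Quot scheme that parametrises subbundles $A$ of positive degree with $\mu_{\min}(A)>\mu_{\max}(F^*E/A)$. These are the proper non-zero Harder--Narasimhan steps. Their degrees are bounded, so $Q$ is of finite type.

For $n<p$, the composition of an $n$-jet of $S$ with Frobenius is a constant jet. So an $n$-jet has a canonical \emph{horizontal} lift through each point of $T^{(p)}$ over its base point. Along this lift, our bundle restricts to $f_n^*E$. Let
\[Q_n:=J_n(Q)\times_{J_n(T^{(p)})}\bigl(T^{(p)}\times_SJ_n(S)\bigr)\]
be the scheme of $n$-jets of $Q$ with horizontal image. Then $Q_0=Q$, and every bad jet lies in the image of $Q_{p-1}\to J_{p-1}(S)$.

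The lifts of an $(n-1)$-jet of $S$ to an $n$-jet form an affine space of dimension $d$. The Kodaira--Spencer map is surjective. So by Lemmas~\ref{l:rank} and \ref{l:obstruction}, the geometric fibres of $Q_n\to Q_{n-1}$ have dimension at most $d-e$.

Next we bound $\dim Q$. Each tangent space of $Q$ injects into that of $T^{(p)}$, because $H^0(C,\cG)=0$. The horizontal vectors form a subspace of codimension at most $D$. By the case $n=1$, the tangent space of $Q$ meets it in dimension at most $d-e$. Hence $\dim Q\leq D+d-e$. Altogether,
\[\dim Q_{p-1}\leq D+p(d-e)<pd.\]
We take $\Sigma$ to be the closure of the image of $Q_{p-1}$.
\end{proof}

\subsection{Proof of Theorems~\ref{t:B} and \ref{t:C}}
Let $L=\F_q(\!(u)\!)$. The derivation $\partial=d/du$ extends uniquely to $L^\sep$. It defines a ring homomorphism
\[\tau:L^\sep\to L^\sep[\varepsilon]/\varepsilon^p,\qquad a\mapsto\sum_{i<p}\frac{\partial^ia}{i!}\varepsilon^i.\]
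Composition with $\tau$ sends $s\in S(L)$ to a jet $j(s)\in J_{p-1}(S)(L)$.

For a curve $C$ over $L^\sep$, base change along $\tau$ gives a deformation $C_\tau$ with a projection $\mathrm{pr}:C_\tau\to C$ that is the identity on $C$. As absolute Frobenius commutes with $\mathrm{pr}$, we have $f_{p-1}=F\circ\mathrm{pr}$. Pullback along $\mathrm{pr}$ therefore shows:
\begin{enumerate}
\item[($**$)] If $E$ and a subbundle $A\subseteq F^*E$ are defined over $L^\sep$, then $A$ extends to a subbundle of $f_{p-1}^*E$ on $C_\tau$.
\end{enumerate}
This applies to the Harder--Narasimhan steps of $F^*E$, which are defined over the same field as $E$.

\begin{Lemma}\label{l:null}
The set of $s\in S(L)$ with $j(s)\in\Sigma$ is closed and has measure zero.
\end{Lemma}
\begin{proof}
It is closed because $j$ is continuous. In \'etale coordinates, $S(L)$ is locally isomorphic to $L^d$, and $\Sigma$ maps into a hypersurface $\{\Phi=0\}$ of $\mathbb A^{pd}$. Write $a\in L^d$ as $\sum_{j<p}b_ju^j$ with $b_j\in(L^p)^d$. This identifies the locally compact groups $L^d$ and $(L^p)^{pd}$.

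The vector $(\partial^ia/i!)_{i<p}$ is obtained from $(b_j)_{j<p}$ by a unipotent matrix over $L$. So $\Phi$ becomes a non-zero polynomial in the $b_j$. Its zero set in $(L^p)^{pd}$ has Haar measure zero.
\end{proof}

\begin{Lemma}\label{l:stable}
Every semistable bundle of degree $0$ and rank less than $p$ on a curve $C$ over $L^\sep$ is an iterated extension of geometrically stable bundles of degree $0$.
\end{Lemma}
\begin{proof}
Put $k=L^\sep$. It suffices to treat a simple object $E$ in the abelian category of semistable bundles of degree $0$ on $C$. The division algebra $\End(E)$ is a purely inseparable field extension of $k$. It acts on the fibre of $E$ at a $k$-point, so its degree divides $\rk E<p$. Thus $\End(E)=k$.

Let $E_0\subseteq E_{\overline k}$ be a stable subbundle of degree $0$, defined over a finite extension $k'$. Its pushforward from $C_{k'}$ to $C$ becomes an iterated extension of copies of $E_0$ over $\overline k$, because $k'\otimes_k\overline k$ is local. This pushforward maps non-trivially to $E$, hence onto $E$. So all Jordan--H\"older factors of $E_{\overline k}$ are isomorphic to $E_0$. If there were more than one, a composition $E_{\overline k}\twoheadrightarrow E_0\hookrightarrow E_{\overline k}$ would be a non-scalar endomorphism.
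\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
By Lemma~\ref{l:null}, it suffices to consider $s$ with $j(s)\notin\Sigma$. Let $C=\mathcal C_s\otimes_LL^\sep$, so that $C_\tau$ is the deformation defined by $j(s)$. Suppose that Frobenius destabilises a semistable bundle $E$ of degree $0$ and rank at most $r$ on $C$. By Lemma~\ref{l:stable}, we may take $E$ geometrically stable. Then ($**$) shows that $j(s)$ is bad, contradicting Proposition~\ref{p:jets}. So Proposition~\ref{p:compact} applies in all ranks up to $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:C}]
Suppose that $E$ is semistable of rank $2$ and degree $0$ over $L^\sep$, and that $F^*E$ has a line subbundle $A$ of positive degree. Then $\theta$ is a non-zero map from a line bundle of degree $-2$ to one of degree $-2\deg A$. So it is an isomorphism.

Lemma~\ref{l:obstruction} does not use \eqref{eq:bound}. It shows that the obstruction to extending $A$ to first order along $C_\tau$ is, up to sign, the image of the Kodaira--Spencer class under $\theta_*$. This is non-zero, contradicting ($**$). So Proposition~\ref{p:compact} applies.

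For the last sentence, write the curve as $\mathcal C_s$, with $S$ \'etale over the moduli stack and $s\in S(L)$ for a local field $L$. If the Kodaira--Spencer class vanishes, then $s\in S(L^p)$, and we replace $L$ by the local field $L^p$. This process stops unless $s$ is defined over $\bigcap_nL^{p^n}=\F_q$.
\end{proof}

\section{Counterexamples in which...}
We finish by showing why the main theorems need their hypotheses.

\subsection{a strongly semistable bundle is not a representation}\label{s:laszlo}
We use an example of Laszlo \cite{Ls}, in the coordinates of \cite[\S4]{EL}. Let $p=2$, and let $X$ be the curve $y^2+x(x+1)y=x^5+x^2+x$ of genus $2$. The moduli space of semistable bundles of rank $2$ with trivial determinant is $\P^3$. It meets $Z$ only in $[1:1:1:1]$, by \cite[\S6]{LP1}, and
\[\psi([a:1:1:1])=[a^2+1:1:1:1]\qquad\text{for }a\neq1.\]
The orbit of $a=t$ is $t,\ t^2+1,\ t^4,\ t^8+1,\dots$. It never reaches $1$, but it accumulates there. So the corresponding bundle is strongly semistable, and by Theorem~\ref{t:A} it does not come from a representation.

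\subsection{the field is inseparable or the rank is large}\label{s:rank}
On every curve of genus $g\geq2$ over $K$, the locus $Z$ is non-empty in every rank $r\geq2$ \cite[Appendix]{LP2}. So one cannot replace $L^\sep$ by the algebraic closure of $L$ in Theorem~\ref{t:B}.

Nor can one allow all ranks. Let $C$ be any curve of genus $g\geq2$ over $L^\sep$, and let $A$ be a line bundle of degree $(p-1)(1-g)$. Its pushforward under relative Frobenius has rank $p$ and degree $0$, and is geometrically stable \cite[Proposition~1.2]{LaP}. The pushforward $E=F_*A$ under absolute Frobenius is obtained from it by restricting scalars along a purely inseparable extension of degree $p$. Hence $E$ is a semistable bundle of rank $p^2$ and degree $0$ on $C$. But $F^*E$ surjects onto $A$, so it is unstable, and $E$ does not come from a representation.

\end{document}
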